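\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{relthm}{Theorem A$'$}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{thm}[subsubsection]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\GMaps}{GMaps}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Nrd}{Nrd}
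\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Generic sections over higher-dimensional bases]{Contractibility of spaces of generic sections over higher-dimensional bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a complex variety of dimension $r\geq 1$. The $K$-points of a quasi-projective variety $Y$ form a topological space. We prove that its homotopy type is unchanged by purely transcendental extensions of $K$, is a stable birational invariant of smooth projective $Y$, and is trivial in the Tsen--Lang range. In particular, the space of rational maps from $\bbP^r$ to any Fano complete intersection is contractible. A surface can replace $\bbP^r$ in this statement if and only if it is ruled. For $r\geq 2$, every finite polyhedron is a retract of the space of $K$-points of a smooth Fano variety.
\end{abstract}

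\maketitle

\section{Introduction}

Spaces of generically defined sections over a curve are often contractible. In this paper we replace the curve by a variety of any dimension. We prove a topological form of the Tsen--Lang theorem (Theorem \ref{thm:Lang}), and we show that the homotopy type of the space of generic sections is a stable birational invariant of both the base and the fiber (Theorem \ref{thm:bir}).

We also show where contractibility stops. It fails for suitable Fano hypersurfaces over every non-uniruled base of dimension at least two (Theorem \ref{thm:nonruled}). If the Fano variety is allowed to vary over the base, every finite polyhedron occurs as a retract (Theorem \ref{thm:universal}).

\ssec{The first main theorem}

\sssec{}
Throughout, $X$ is an irreducible complex variety of dimension $r\geq 1$ and $K=\bbC(X)$. Let $Y\subseteq\bbP^n_K$ be a quasi-projective scheme. The homogeneous coordinates of a $K$-point of $Y$ lie in a finite-dimensional complex subspace of $K$. Letting them move continuously inside such subspaces defines a topology on $Y(K)$, see Section \ref{ssec:topology}.

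When $Y$ is defined over $\bbC$, we also write $\GMaps(X,Y)$ for $Y(K)$. This is the space of rational maps $X\dto Y$ of all degrees. The degree of a map can drop in a limit.

An \emph{equivalence} is a weak homotopy equivalence, and a space is \emph{contractible} if it is equivalent to a point.

\begin{mainthm}\label{thm:Lang}
Let $Y\subseteq\bbP^n_K$ be the zero locus of homogeneous polynomials of positive degrees $d_1,\dots,d_k$. If $\sum_i d_i^{\,r}\leq n$, then $Y(K)$ is contractible.
\end{mainthm}

\begin{rem}
That $Y(K)$ is nonempty is the theorem of Tsen, Lang and Nagata \cite{Lang,Nagata}. For $r=1$, the homological version of Theorem \ref{thm:Lang} is the higher Tsen theorem of Beraldo, Kazhdan and Schlank \cite[Section 7]{BKS}. We follow their idea of combining Tsen's count with a weak Lefschetz theorem. For the rest of the paper we need a relative form.
\end{rem}

\begin{relthm}
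Let $Y$ be a projective $K$-scheme and $Z\subseteq Y\times\bbP^N_K$ a closed subscheme. Suppose that the fiber of $Z$ over each scheme point $y\in Y$ is, as a set, the zero locus of forms over $\kappa(y)$ whose degrees $d_i\geq1$ satisfy $\sum_i d_i^{\,r}\leq N$. Then $Z(K)\to Y(K)$ is an equivalence over every open subset of $Y(K)$.
\end{relthm}

No flatness is assumed. Thus the theorem applies to blow-ups.

\ssec{Motivation}

\sssec{}
For $X$ a curve, Gaitsgory \cite{Gaitsgory} proved the homological contractibility of the space of rational maps to a connected affine variety covered by open subsets of $\bbA^n$. Barlev \cite{Barlev} developed the theory for other kinds of generic data. These results, and the contractibility of generic opers proved in \cite{BKS}, are basic tools in the geometric Langlands program. Gaitsgory conjectured that it is enough for the target to be smooth and birational to $\bbA^n$, see \cite[Conjecture 1.8.6]{Gaitsgory}.

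\sssec{}
Two questions arise. Is the space of generic sections a birational object? And which of these contractibility statements depend on the base being a curve?

For higher-dimensional sources there are results on spaces of \emph{morphisms} of fixed degree, for instance \cite{Mostovoy}. These spaces have a lot of topology, which comes from the absence of base points. The topology used here is modeled on the one that Blanc and Furter \cite{BF} put on the Cremona groups.

\ssec{The second main theorem}

\sssec{}
The following result answers the first question.

\begin{mainthm}\label{thm:bir}
\begin{enumerate}
\item For every quasi-projective $K$-scheme $Y$, the inclusion $Y(K)\to Y(K(t))$ is an equivalence.
\item If $Y$ and $Y'$ are stably birational smooth projective $K$-varieties, then $Y(K)$ and $Y'(K)$ are equivalent.
\item If $Y$ is a smooth quasi-projective $K$-variety that is stably rational over $K$, then $Y(K)$ is contractible.
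\item Let $Y$ be a smooth projective complex variety of positive dimension. If $\GMaps(Y,Y)$ is connected, then $\GMaps(X,Y)$ is contractible for every $X$.
\end{enumerate}
\end{mainthm}

Part (3) is a topological form of Gaitsgory's conjecture, for a base of any dimension and a possibly non-constant target. Part (1) leads far outside the Tsen--Lang range. Combining it with the case $r=1$ of Theorem \ref{thm:Lang} gives:

\begin{cor}\label{cor:ruled}
Let $Y\subseteq\bbP^n_\bbC$ be defined by equations of degrees $d_i$ with $\sum_i d_i\leq n$. If $X$ is stably birational to a curve, then $\GMaps(X,Y)$ is contractible. In particular, $\GMaps(\bbP^r,Y)$ is contractible for all $r\geq1$.
\end{cor}

\begin{rem}
Parts (2) and (4) parallel known properties of $R$-equivalence and of birational motivic homotopy theory \cite{AM,KS,Maity}. In those theories points move along rational curves. Here they move along arbitrary complex curves, and we retain the topology of the parameter spaces.
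\end{rem}

\ssec{Failure of contractibility}

\sssec{}
We turn to the second question. The hypothesis on $X$ in Corollary \ref{cor:ruled} cannot be removed.

\begin{mainthm}\label{thm:nonruled}
\begin{enumerate}
\item If $r\geq2$ and $X$ is not uniruled, there is a smooth complex Fano hypersurface $Y$ such that $\GMaps(X,Y)$ is disconnected.
\item Let $X=E^r$, with $E$ an elliptic curve. For all $\mu\geq4$ and $d\geq2\mu+1$, there is a smooth hypersurface $Y\subseteq\bbP_\bbC^{\mu^r-1}$ of degree $d$ such that $\GMaps(X,Y)$ is disconnected.
\end{enumerate}
\end{mainthm}

By (2), for $d\geq 9$ the bound $n\geq d^r$ of Theorem \ref{thm:Lang} cannot be lowered to $n\geq\lfloor(d-1)/2\rfloor^r-1$, even for smooth hypersurfaces with constant coefficients. Since a uniruled surface is birationally ruled, part (1) and Corollary \ref{cor:ruled} settle the case of surfaces.

\begin{cor}
For a complex surface $X$, the following are equivalent:
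\begin{enumerate}
\item $X$ is birational to $C\times\bbP^1$ for some curve $C$;
\item $\GMaps(X,Y)$ is contractible for every Fano complete intersection $Y$;
\item $\GMaps(X,Y)$ is connected for every smooth Fano hypersurface $Y$.
\end{enumerate}
\end{cor}

\sssec{}
For non-constant targets, contractibility fails over every base of dimension at least two, including the plane.

\begin{mainthm}\label{thm:universal}
Suppose $r\geq2$. For every nonempty finite simplicial complex $\Sigma$, there is a smooth Fano complete intersection of quadrics $Y$ over $K$ such that $\Sigma$ is a retract of $Y(K)$.
\end{mainthm}

\begin{rem}
Degenerations built from anisotropic forms were used by Koll\'ar \cite[Section 5]{Kollar} to produce many $R$-equivalence classes, and by Schreieder \cite{Sch1,Sch2} to obstruct stable rationality. The proofs of Theorems \ref{thm:nonruled} and \ref{thm:universal} belong to this circle of ideas.

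By Theorem \ref{thm:bir}, the hypersurfaces of Theorem \ref{thm:nonruled} are not stably rational. We claim no priority for this by-product or for the degeneration behind it. Rationality in fixed degree is the subject of the recent work \emph{The rationality problem for hypersurfaces of degree at least five}, cited in \cite{LX}.
\end{rem}

\begin{rem}
Our results have limits. We prove nothing new about opers, and we do not extend Corollary \ref{cor:ruled} to all rationally connected targets. Nor do we decide whether, for $r=1$, two $K$-points of a Fano hypersurface can always be joined by a chain of \emph{rational} curves over $K$.
\end{rem}

\ssec{Outline of the proofs}

\sssec{}
Write $K$ as the fraction field of a finitely generated algebra $A$. We first replace $Y(K)$ by the space of nonzero solutions with coordinates in $A$. This does not change the homotopy type, because the representatives of a given point form an infinite-dimensional vector space with its origin removed. The solutions of bounded degree form a cone. In the Tsen--Lang range this cone has many more variables than equations, so its link is highly connected. This gives Theorems \ref{thm:Lang} and A$'$.

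\sssec{}
The fibers of a blow-up are linear spaces, so Theorem A$'$ gives invariance in $Y$. For invariance in $K$, take a compact family of solutions $z(t)$ with coordinates in $A[t]$. A single element $a\in A$ of large valuation satisfies $z(a)\neq0$ for the whole family, as in Kronecker's substitution. Then $z(\lambda t+(1-\lambda)a)$ deforms the family into solutions over $A$.

\sssec{}
For Theorem \ref{thm:nonruled}, embed $X$ in $\bbP^n$ with coordinates $w_i$ and quadratic equations $f_i$, and consider the singular hypersurface
$$
\sum_i w_i f_i(w)^\mu=0.
$$
We arrange that $\sum_i w_i\xi_i^\mu$ has no nontrivial zero over $K$. Then no deformation of the inclusion of $X$ inside this hypersurface can leave $X$. The resulting disconnectedness persists for a very general smoothing that contains $X$. Theorem \ref{thm:universal} uses a similar construction near a point of the base.

\ssec{Structure of the paper}
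Section \ref{sec:prelim} defines the topology and recalls two classical theorems. Section \ref{sec:Lang} proves Theorems \ref{thm:Lang} and A$'$. Sections \ref{sec:base} and \ref{sec:target} prove Theorem \ref{thm:bir}. Sections \ref{sec:nonruled} and \ref{sec:universal} prove Theorems \ref{thm:nonruled} and \ref{thm:universal}; they depend only on Section \ref{sec:prelim}.

\section{Notation, background and preliminaries}\label{sec:prelim}

\ssec{The space of rational points}\label{ssec:topology}

\sssec{}
Fix a finitely generated $\bbC$-subalgebra $A\subseteq K$ with fraction field $K$, and a finite-dimensional subspace $A_1\ni1$ that generates $A$. Let $A_e$ be the span of all products of $e$ elements of $A_1$. The theory of the Hilbert polynomial gives
\begin{equation}\label{eqn:Hilbert}
\dim A_e=c_Ae^r+O(e^{r-1}),\qquad c_A>0.
\end{equation}

\sssec{}
Let $\bbP^n(K)_e$ be the image of the natural map
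$$
q_e:\bbP(A_e^{n+1})\longrightarrow\bbP^n(K),
$$
whose source is a complex projective space. Two vectors $z,z'$ have the same image exactly when $z_iz_j'=z_jz_i'$ for all $i,j$. This is a closed algebraic equivalence relation, and its classes are linear subspaces.

By \cite{Brumfiel}, the quotient of a compact semialgebraic set by a closed semialgebraic equivalence relation is a compact semialgebraic set, and the quotient map is semialgebraic. We give $\bbP^n(K)_e$ this structure. The inclusions $\bbP^n(K)_e\subseteq\bbP^n(K)_{e+1}$ are closed embeddings, and we give $\bbP^n(K)$ the colimit topology.

\sssec{}
For a locally closed subscheme $Y\subseteq\bbP^n_K$, we give $Y(K)$ the subspace topology and set
$$
Y(K)_e:=Y(K)\cap\bbP^n(K)_e,\qquad Q_e(Y):=q_e^{-1}(Y(K)).
$$
If $Y$ is closed, then $Q_e(Y)$ is Zariski closed: each equation of $Y$ expands into finitely many complex homogeneous equations. In general, $Y(K)$ is therefore locally closed and is the colimit of the $Y(K)_e$.

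Every compact subset of $Y(K)$ lies in some $Y(K)_e$. A compact subset of an open set $\Omega\subseteq Y(K)$ lies in a compact semialgebraic subset of some $\Omega\cap Y(K)_e$.

\begin{lem}\label{lem:functorial}
The topology on $Y(K)$ does not depend on $A$, on $A_1$, or on the embedding of $Y$. Morphisms $Y\to Y'$ and finitely generated extensions $K\subseteq K'$ induce continuous maps, which send each stage of the filtration semialgebraically into a stage. The bijection $(Y\times Y')(K)\to Y(K)\times Y'(K)$ and its inverse are continuous on compact subsets.
\end{lem}

\begin{proof}
Let $A'_\bullet$ be a filtered algebra chosen as above for $K'$. For each $e$ there are $g\neq0$ and $e'$ with $gA_e\subseteq A'_{e'}$, and multiplication by $g$ does not change a point of projective space. This treats field extensions. Taking $K'=K$ gives independence of $A$ and $A_1$.

Given $Y\to Y'$, cover $Y$ by finitely many open sets on each of which the morphism is given by forms over $A$, of one degree and without common zero. On the corresponding parts of $Q_e(Y)$, these forms define algebraic maps to some $Q_{e'}(Y')$. They descend continuously, because $Q_e(Y)\to Y(K)_e$ is proper and surjective. Independence of the embedding follows. For products, use the two projections in one direction and $(z,z')\mapsto z\otimes z'$ in the other.
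\end{proof}

\sssec{}\label{sssec:chains}
Let $Y$ be projective. The path components of $Y(K)$ are open, since each $Y(K)_e$ is a polyhedron. So they are its connected components. The fibers of $q_e$ are connected. Hence two points lie in the same component of $Y(K)$ if and only if, for some $e$, their representatives lie in the same component of $Q_e(Y)$. In that case the representatives are joined by a chain of images of morphisms $B\to Q_e(Y)$, with $B$ a smooth connected projective curve.

Suppose that $Y$ is defined over $\bbC$. Locally on $B$, such a morphism lifts to a nowhere vanishing map to $A_e^{n+1}$. It therefore defines a rational map $B\times X\dto Y$. This map is regular at the generic point of every $\{b\}\times X$, where it restricts to the $K$-point given by $b$.

\ssec{Two classical theorems}

\sssec{}
The first is a case of Smale's Vietoris theorem \cite{Smale}. His local connectivity hypotheses hold because compact semialgebraic sets are polyhedra.

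\begin{thm}\label{thm:Smale}
Let $p$ be a continuous semialgebraic surjection between compact semialgebraic sets. If all fibers of $p$ are $k$-connected, with $k\geq1$, then $p$ induces bijections on $\pi_i$ for $0\leq i\leq k$ and all base points.
\end{thm}

The second is a theorem of Lefschetz type, see \cite{Hamm} and \cite[Part II]{GM}. Its projective homological form is the one used in \cite[Section 6]{BKS}.

\begin{thm}\label{thm:Hamm}
Let $V\subseteq\bbC^M$ be the common zero locus of $k$ homogeneous polynomials of positive degree. Then $V\cap S^{2M-1}$ is $(M-k-2)$-connected.
\end{thm}

\sssec{}
Call a map $p:P\to T$ a \emph{strong equivalence} if $p^{-1}(\Omega)\to\Omega$ is an equivalence for every open $\Omega\subseteq T$.

Choose a Hermitian inner product on $A$. Let $S_m$ be the unit sphere of $A_m^{N+1}$, and give $S=\bigcup_mS_m$ the colimit topology.

\begin{lem}\label{lem:criterion}
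Let $Y$ be projective and $P\subseteq Y(K)\times S$ a subspace such that each
$$
P_{e,m}:=P\cap(Y(K)_e\times S_m)
$$
is compact and semialgebraic. Suppose that, for all $e$ and $k$ and all sufficiently large $m$, every fiber of $P_{e,m}\to Y(K)_e$ is nonempty and $k$-connected. Then $P\to Y(K)$ is a strong equivalence.
\end{lem}

\begin{proof}
Let $T\subseteq Y(K)_e$ be compact and semialgebraic. Apply Theorem \ref{thm:Smale} to $P_{e,m}|_T\to T$ and let $m$ grow. Every compact subset of $P|_T$ lies in some $P_{e,m}$, so $P|_T\to T$ is an equivalence. Now pass to the filtered colimit over all such $T$ contained in a given open set.
\end{proof}

\ssec{Resolution of rational maps}

\sssec{}\label{sssec:Hironaka}
We use the following form of Hironaka's theorem \cite{Hironaka}, over a field of characteristic zero. A rational map from a smooth quasi-projective variety to a projective variety becomes a morphism after a sequence of blow-ups with smooth centers, all lying over its indeterminacy locus. Also, every smooth quasi-projective variety is open in a smooth projective one.

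\section{A higher Tsen--Lang theorem}\label{sec:Lang}

\ssec{Clearing denominators}

\sssec{}
Let $Z$ be a projective $K$-scheme with a morphism $\phi:Z\to\bbP^N_K$. Set
$$
\wh Z:=\{(z,w)\in Z(K)\times S\mid w\text{ represents }\phi(z)\}.
$$

\begin{lem}\label{lem:cone}
The projection $\wh Z\to Z(K)$ is a strong equivalence.
\end{lem}

\begin{proof}
Fix $e$. There is $e'$ such that, for every $z\in Z(K)_e$, the point $\phi(z)$ has a representative $w_0\in A_{e'}^{N+1}$. The fiber of $\wh Z_{e,m}$ over $z$ is the unit sphere in the complex vector space
$$
Kw_0\cap A_m^{N+1}\ \supseteq\ A_{m-e'}w_0.
$$
Since $r\geq1$, its dimension tends to infinity with $m$, uniformly in $z$. Apply Lemma \ref{lem:criterion}.
\end{proof}

\ssec{Counting equations}

\sssec{}
We prove Theorem A$'$. Theorem \ref{thm:Lang} is the case where the base is $\Spec K$.

\begin{proof}[Proof of Theorem A$'$]
\emph{Step 1.} We show that finitely many systems of equations suffice. Embed $Y$ in a projective space, and let $y$ be a scheme point of $Y$. After rescaling, the forms defining $Z_y$ are the values at $y$ of bihomogeneous polynomials $F_i$ with coefficients in $A$. The zero locus of the $F_i$ and the set $Z$ have the same fiber over $y$. By Chevalley's theorem, they agree over a dense open subset of the closure of $y$.

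By Noetherian induction, there is a finite list of systems $(F_i)$ with the following two properties. In each system, the degrees $d_i$ in the coordinates of $\bbP^N$ satisfy $\sum_i d_i^{\,r}\leq N$. For each $y\in Y(K)$, the set $Z_y(K)$ is defined by one of these systems.

\emph{Step 2.} Form $\wh Z$ using the projection to $\bbP^N_K$. By Lemma \ref{lem:functorial}, we may identify it with
$$
P:=\{(y,w)\in Y(K)\times S\mid (y,[w])\in Z(K)\},
$$
since the two topologies agree on compact subsets. Fix $e$, and represent the points $y\in Y(K)_e$ by vectors with entries in $A_e$. There is $b$, depending only on $e$, such that all the forms $F_i(y,-)$ have coefficients in $A_b$. Thus
$$
w\in A_m^{N+1}\quad\Longrightarrow\quad F_i(y,w)\in A_{d_im+b}.
$$
So the fiber of $P_{e,m}$ over $y$ is cut out in $S_m$ by at most $\sum_i\dim A_{d_im+b}$ complex homogeneous equations.

\emph{Step 3.} By \eqref{eqn:Hilbert}, the number of variables minus the number of equations is at least
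$$
(N+1)\dim A_m-\sum_i\dim A_{d_im+b}
=c_A\Big(N+1-\sum_i d_i^{\,r}\Big)m^r+O(m^{r-1}).
$$
This tends to infinity for each of our finitely many systems. By Theorem \ref{thm:Hamm} and Lemma \ref{lem:criterion}, the composition $\wh Z\to Z(K)\to Y(K)$ is a strong equivalence. The first arrow is one by Lemma \ref{lem:cone}, hence so is the second.
\end{proof}

\begin{example}
Let $r=2$ and let $D$ be a central division algebra of degree $m$ over $K$. The hypersurface $\Nrd(z)=w^m$ in $\bbP^{m^2}_K$ has no $K$-point with $w=0$. By Theorem \ref{thm:Lang}, the group of $K$-points of $SL_1(D)$ is contractible.
\end{example}

\section{Changing the base}\label{sec:base}

In this section we prove part (1) of Theorem \ref{thm:bir}.

\ssec{A substitution}

\sssec{}\label{sssec:valuation}
Let $\nu:K^\times\to\bbZ$ be a valuation that is trivial on $\bbC^\times$. Elements with distinct valuations are linearly independent over $\bbC$. Hence $\nu$ is bounded on each $A_e\smallsetminus\{0\}$.

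\begin{lem}\label{lem:Kronecker}
For each $e$ there is $a\in A$ such that, for all $\lambda\in[0,1]$, the $A$-algebra map
$$
\sigma_\lambda:A[t]\longrightarrow A[t],\qquad t\longmapsto\lambda t+(1-\lambda)a
$$
is injective on $V_e:=A_e+A_et+\dots+A_et^e$.
\end{lem}

\begin{proof}
For $\lambda\neq0$, the map is an automorphism for any $a$. For $\lambda=0$, choose a non-constant $x\in A$ and a valuation $\nu$ as above with $\nu(x)\neq0$. Suppose $|\nu|\leq M$ on $A_e\smallsetminus\{0\}$, and put $a=x^{2M+1}$. The nonzero terms of a sum $\sum_ic_ia^i$ with $c_i\in A_e$ then have distinct valuations. So the sum vanishes only if all the $c_i$ do.
\end{proof}

\ssec{The homotopy}

\sssec{}
Let $\overline Y\subseteq\bbP^n_K$ be the closure of $Y$. Choose forms $f_1,\dots,f_k$ over $A$, of positive degree, whose common zero locus is $\overline Y\smallsetminus Y$. Extend the inner product of $A$ to $A[t]$.

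For $R=A$ or $R=A[t]$, let $\wh Y_R$ be the space of unit vectors $z\in R^{n+1}$ that satisfy the equations of $\overline Y$ and have $f_j(z)\neq0$ for some $j$. Apply Lemma \ref{lem:cone} to $\overline Y$ and restrict to the open set of points of $Y$. It shows that
$$
\wh Y_A\to Y(K)\qquad\text{and}\qquad\wh Y_{A[t]}\to Y(K(t))
$$
are equivalences. So it is enough to treat the inclusion $\wh Y_A\subseteq\wh Y_{A[t]}$.

\sssec{}
Let $T\subseteq\wh Y_{A[t]}$ be compact. The elements $f_j(z)$ with $z\in T$ all lie in a single $V_e$. Choose $a$ as in Lemma \ref{lem:Kronecker}.

Since $\sigma_\lambda$ is an $A$-algebra map, $\sigma_\lambda(z)$ still satisfies the equations of $\overline Y$. Moreover, $f_j(\sigma_\lambda z)=\sigma_\lambda(f_j(z))$ is nonzero whenever $f_j(z)$ is. Thus
$$
(z,\lambda)\longmapsto\sigma_\lambda(z)/\|\sigma_\lambda(z)\|
$$
is a homotopy $T\times[0,1]\to\wh Y_{A[t]}$. It is the inclusion at $\lambda=1$, lands in $\wh Y_A$ at $\lambda=0$, and fixes $T\cap\wh Y_A$. Hence every map from a disc with boundary in $\wh Y_A$ can be deformed into $\wh Y_A$ relative to its boundary. This proves Theorem \ref{thm:bir}(1).

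\section{Changing the target}\label{sec:target}

\ssec{Birational morphisms}

\begin{prop}\label{prop:birational}
A birational morphism $f:Y_1\to Y$ of smooth projective $K$-varieties induces a strong equivalence on $K$-points.
\end{prop}

\begin{proof}
Suppose first that $f$ is the blow-up of a smooth center with ideal $I$. Generators of a twist of $I$ embed $Y_1$ in some $Y\times\bbP^N_K$. Each fiber is a nonempty linear subspace, so it is defined by at most $N$ linear forms. Theorem A$'$ applies.

In general, Section \ref{sssec:Hironaka} provides birational morphisms
$$
Y_3\xrightarrow{\,h\,}Y_2\xrightarrow{\,g\,}Y_1\xrightarrow{\,f\,}Y
$$
such that $fg$ and $gh$ are compositions of blow-ups with smooth centers. Restrict everything to an open subset of $Y(K)$. Then $fg$ and $gh$ are equivalences, so $g$ has a left and a right inverse in the homotopy category. Therefore $g$ is an equivalence, and so is $f$.
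\end{proof}

\sssec{}
By Theorem A$'$ with no equations, $(Y\times\bbP^m)(K)\to Y(K)$ is an equivalence. Any two birational smooth projective varieties are dominated by a third. So the proposition proves Theorem \ref{thm:bir}(2).

\ssec{Rational maps}

\sssec{}
Let $\phi:Y\dto Y'$ be a rational map of smooth projective $K$-varieties. Resolve it by morphisms $Y\leftarrow\wt Y\to Y'$, with $\wt Y$ smooth, projective and birational to $Y$. Proposition \ref{prop:birational} gives a morphism
$$
\phi_*:Y(K)\longrightarrow Y'(K)
$$
in the homotopy category. It is independent of $\wt Y$, since any two resolutions are dominated by a third.

If $\psi:Y'\dto Y''$ is regular at the image under $\phi$ of the generic point, then
\begin{equation}\label{eqn:compose}
(\psi\phi)_*=\psi_*\phi_*.
\end{equation}
To see this, resolve $\psi$ by a morphism $\wt Y'\to Y'$ that is an isomorphism over the domain of $\psi$. Then $\phi$ lifts to a rational map $Y\dto\wt Y'$, and a resolution of this lift computes both sides.

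\begin{proof}[Proof of Theorem \ref{thm:bir}(4)]
By Section \ref{sssec:chains}, the identity of $Y$ is joined to a constant map by a chain of families $\Phi:B\times Y\dto Y$. Each $\Phi$ is regular at the generic point of every $\{b\}\times Y$. Let $i_b$ be the inclusion of this fiber and put $\phi_b=\Phi i_b$.

Extend scalars to $K=\bbC(X)$. By \eqref{eqn:compose}, $(\phi_b)_*=\Phi_*(i_b)_*$. The maps $i_b:Y(K)\to(B\times Y)(K)$ are mutually homotopic, since $B(\bbC)$ is connected and maps continuously to $B(K)$. So $(\phi_b)_*$ does not depend on $b$. It follows that the identity of $Y(K)$ factors through a point in the homotopy category.
\end{proof}

\ssec{Open varieties}

\begin{lem}\label{lem:open-affine}
If $U\subseteq\bbA^n_K$ is open and nonempty, then $U(K)$ is contractible.
\end{lem}

\begin{proof}
Choose a nonzero polynomial $f$ over $A$, of degree $\delta$, that vanishes outside $U$. Let $T\subseteq U(K)$ be compact. There is $e$ such that each $x\in T$ has the form $(z_1/z_0,\dots,z_n/z_0)$ with $z_i\in A_e$. For $a\in K^n$, Taylor expansion gives
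\begin{equation}\label{eqn:Taylor}
f((1-\lambda)x+\lambda a)=\sum_{|\alpha|\leq\delta}c_\alpha(x,\lambda)\lambda^{|\alpha|}a^\alpha.
\end{equation}
For given $x$ and $\lambda$, the coefficients $c_\alpha(x,\lambda)$ are not all zero. Each is a quotient of two elements of a fixed space $A_b$.

Take a surjective valuation $\nu$ as in Section \ref{sssec:valuation}. There is $M$ such that $|\nu(c_\alpha(x,\lambda))|\leq M$ whenever this coefficient is nonzero. Choose $a$ with $\nu(a_i)=(2M+1)(\delta+1)^{i-1}$. For $\lambda\in(0,1]$, the nonzero terms of \eqref{eqn:Taylor} have distinct valuations, so their sum is nonzero. Hence $(1-\lambda)x+\lambda a$ contracts $T$ to $a$ inside $U(K)$.
\end{proof}

\sssec{}
By a \emph{chart} of a $K$-variety we mean a nonempty open subset isomorphic to an open subset of $\bbA^n_K$. The next lemma is due to Gromov \cite[Section 3.5]{Gromov}; see also \cite{BB}. We include the proof because $K$ is not algebraically closed.

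\begin{lem}\label{lem:Gromov}
If every $K$-point of a smooth variety lies in a chart, the same is true of its blow-up along a smooth center.
\end{lem}

\begin{proof}
It is enough to consider a $K$-point above the center. We may assume that it is a normal direction $v$ at the origin to an irreducible closed subvariety $C\subseteq\bbA^n_K$, smooth at the origin and of dimension $m\leq n-2$.

The closed cone over $C$ with vertex $0$ and the linear space $T_0C+Kv$ both have dimension at most $m+1$. As $K$ is infinite, there is a linear projection $\pi:\bbA^n\to\bbA^{m+1}$ whose kernel meets each of them only at $0$. Then $\pi|_C$ is finite, and its fiber over $0$ is the reduced origin. So it is a closed immersion over an affine neighborhood $V$ of $0$. After shrinking $V$, the image is a smooth hypersurface $f=0$. Note that $df(\pi v)\neq0$.

Write the coordinates on $\pi^{-1}(V)$ as $(x,u)\in V\times\bbA^{n-m-1}$. On $C$ we have $u=g(x)$, with $g$ regular on $V$. After replacing $u$ by $u-g(x)$, the center is $\{f=0,\ u=0\}$. The open subset of the blow-up where $f$ generates the ideal of the exceptional divisor is $V\times\bbA^{n-m-1}$, with coordinates $(x,u/f)$. It contains the direction $v$.
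\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bir}(3)]
Since $Y(K)$ is a retract of $(Y\times\bbA^m)(K)$, we may assume that $Y$ is rational. Let $\overline Y$ be a smooth projective compactification. Resolve a birational map $\bbP^n_K\dto\overline Y$ by blowing up smooth centers, obtaining $f:W\to\overline Y$. Put $U=f^{-1}(Y)$. By Proposition \ref{prop:birational}, $U(K)\to Y(K)$ is an equivalence.

By Lemma \ref{lem:Gromov}, $U(K)$ is covered by the $K$-points of charts of $U$. Finitely many charts suffice, since $U$ is Noetherian. Any finite intersection of charts is a chart, since $U$ is irreducible. By Lemma \ref{lem:open-affine}, we have a finite open cover of $U(K)$ all of whose intersections are contractible. Induction on the number of open sets, using the van Kampen, Mayer--Vietoris and Hurewicz theorems, shows that $U(K)$ is contractible.
\end{proof}

\section{Non-uniruled bases}\label{sec:nonruled}

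In this section $X$ is smooth, projective and not uniruled.

\ssec{A singular hypersurface and its smoothings}

\begin{lem}\label{lem:degree}
Let $B$ be a smooth connected projective curve and $\Phi:B\times X\dto X$ a rational map. If its restriction $\phi_b$ to $\{b\}\times X$ is birational for one $b$, then it is birational for all $b$.
\end{lem}

\begin{proof}
The indeterminacy locus has codimension at least two, so every $\phi_b$ is defined. Resolve $\Phi$ by blow-ups with smooth centers, obtaining $\wt\Phi:W\to X$. Let $H$ be ample on $X$. Since $W\to B$ is flat, the number $(\wt\Phi^*H)^r\cdot W_b$ does not depend on $b$.

The cycle $W_b$ consists of the strict transform of $\{b\}\times X$, with multiplicity one, and of exceptional divisors. The latter are ruled of dimension $r$, so they do not dominate $X$ and contribute zero. Thus our number equals $\deg(\phi_b)H^r$, where a non-dominant map has degree zero.
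\end{proof}

\sssec{}
Recall that a form is \emph{anisotropic} if it has no nontrivial zero.

\begin{prop}\label{prop:smoothing}
Let $X\subseteq\bbP^n_\bbC$ be defined as a scheme by quadrics, with $n>2r$. Let $(\eta_0:\dots:\eta_n)\in\bbP^n(K)$ be its generic point, and suppose that $\sum_i\eta_i\xi_i^\mu$ is anisotropic over $K$. Then, for every $d\geq2\mu+1$, there is a smooth hypersurface $Y\supseteq X$ of degree $d$ such that $\GMaps(X,Y)$ is disconnected.
\end{prop}

\begin{proof}
Let $w_0,\dots,w_n$ be the coordinates. Choose $n+1$ general quadrics $f_0,\dots,f_n$ containing $X$. Their common zero set is $X$. Put
$$
F=w_0^{\,d-2\mu-1}\sum_{i=0}^nw_if_i(w)^\mu,\qquad Y_0=\{F=0\}.
$$
Let $\iota:X\to X$ be the identity and $\gamma:X\to X$ a constant map.

\emph{Step 1. The points $\iota$ and $\gamma$ lie in different components of $Y_0(K)$.} Let $B\to Q_e(Y_0)$ be a curve as in Section \ref{sssec:chains}. Suppose that some $b_0\in B$ gives a birational map of $X$ onto $X\subseteq Y_0$. It suffices to show that every $b\in B$ does.

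Let $s$ be a local parameter at $b_0$. A local lift of the curve is a vector $w(s)\in K[[s]]^{n+1}$ with $F(w(s))=0$. Up to a scalar, $w(0)$ is the image of $(\eta_i)$ under an automorphism of $K$. So $\sum_iw_i(0)\xi_i^\mu$ is anisotropic over $K$, and in particular $w_0(0)\neq0$. Hence
$$
\sum_iw_i(s)f_i(w(s))^\mu=0.
$$
If some $f_i(w(s))$ were nonzero, the terms of lowest order in $s$ would give a nontrivial zero of $\sum_iw_i(0)\xi_i^\mu$. Thus all the $f_i(w(s))$ vanish. The rational map $B\times X\dto Y_0$ therefore lands in $X$, and Lemma \ref{lem:degree} applies.

\emph{Step 2. A general form $G$ of degree $d$ vanishing on $X$ defines a smooth hypersurface.} Away from $X$, this is Bertini's theorem. At a point of $X$, the differentials of such forms span the conormal space, so being singular there imposes $n-r$ linear conditions on $G$. As $n-r>\dim X$, a general $G$ is singular nowhere on $X$.

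It follows that $Y_\epsilon:=\{F+\epsilon G=0\}$ is smooth for all but finitely many $\epsilon\in\bbC$. Every $Y_\epsilon$ contains $X$.

\emph{Step 3. For very general $\epsilon$, the points $\iota$ and $\gamma$ lie in different components of $Y_\epsilon(K)$.} Fix $e$ large enough that both have representatives in $A_e^{n+1}$. The spaces $Q_e(Y_\epsilon)$ are the fibers of a projective morphism $Q\to\bbA^1$, and the two representatives give sections of it.

Let $Q\to Q'\to\bbA^1$ be the Stein factorization. The representatives lie in the same component of $Q_e(Y_\epsilon)$ exactly when the two induced sections of $Q'$ agree at $\epsilon$. This is a Zariski closed condition on $\epsilon$, and it fails at $0$ by Step 1. So it holds for only finitely many $\epsilon$. Choose $\epsilon$ outside the union of these finite sets over all $e$, and with $Y_\epsilon$ smooth. Section \ref{sssec:chains} concludes the proof.
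\end{proof}

\ssec{Anisotropic embeddings}

\sssec{}\label{sssec:anisotropic}
Choose a point of $X$ with local coordinates $x_1,\dots,x_r$. Order the monomials in them by total degree and then lexicographically. The exponent of the smallest monomial in a Taylor expansion defines a valuation $\nu:K^\times\to\bbZ^r$.

If the $\nu(\eta_i)$ are distinct modulo $\mu\bbZ^r$, the nonzero terms of $\sum_i\eta_i\xi_i^\mu$ have distinct valuations. In that case the form is anisotropic.

\begin{proof}[Proof of Theorem \ref{thm:nonruled}(1)]
We may replace $X$ by a smooth projective model. Let $L$ be very ample, and trivialize it near the chosen point. For $m\gg0$, the image of $X$ under the complete linear system of $L^m$ is defined by quadrics \cite{Mumford}.

By Gaussian elimination, $H^0(X,L^m)$ has a basis $\eta_0,\dots,\eta_n$ with distinct valuations. The multiplicity of a divisor at a point is at most its degree, so nonzero sections of $L^m$ vanish to order at most $m(L^r)$. Thus Section \ref{sssec:anisotropic} applies with $\mu=m(L^r)+1$.

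The degree $d=2\mu+1$ grows linearly in $m$, while $n$ grows like $m^r$. Since $r\geq2$, we have $d\leq n$ and $n>2r$ for large $m$. The hypersurface given by Proposition \ref{prop:smoothing} is then Fano.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonruled}(2)]
Embed $E$ in $\bbP^{\mu-1}$ by a line bundle of degree $\mu\geq4$. The image is defined by quadrics \cite{Mumford}. So is its Segre power $E^r\subseteq\bbP^n$, where $n=\mu^r-1>2r$.

At a general point of $E$, the line bundle has a basis of sections with vanishing orders $0,1,\dots,\mu-1$. Their external products are coordinates on $\bbP^n$ whose valuations run through $\{0,\dots,\mu-1\}^r$. Apply Section \ref{sssec:anisotropic} and Proposition \ref{prop:smoothing}.
\end{proof}

\section{Arbitrary homotopy types}\label{sec:universal}

We now prove Theorem \ref{thm:universal}. Assume $r\geq2$.

\ssec{The construction}

\begin{lem}\label{lem:W}
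There is a projective complex algebraic set $W$, containing no rational curve, such that $\Sigma$ is a retract of $W(\bbC)$.
\end{lem}

\begin{proof}
Let $\Sigma$ have $m$ vertices. Radial projection identifies $\Sigma$ with the set of $\xi\in[0,1]^m$ such that $\max_i\xi_i=1$ and the support of $\xi$ is a simplex. This set is a union of faces of the cube.

Embed $[0,1]$ as an arc in an elliptic curve $E$. By Tietze's theorem, $E$ retracts onto this arc. In each of the above faces, replace every factor $[0,1]$ by $E$, and let $W\subseteq E^m$ be the union of the resulting subvarieties. The product retraction $E^m\to[0,1]^m$ restricts to a retraction of $W(\bbC)$ onto $\Sigma$.
\end{proof}

\sssec{}
After a Veronese embedding, $W\subseteq\bbP^{N-1}$ is the zero set of quadrics $f_1(w),\dots,f_c(w)$. Choose a smooth point of $\Spec A$ and local coordinates $x_1,\dots,x_r\in A$ there, so that $A\subseteq\bbC[[x_1,\dots,x_r]]$. Put
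$$
(t_1,t_2,t_3)=(x_1,\ x_2,\ x_1x_2).
$$
Fix $a\geq2c+\dim W+1$ and introduce variables $z_{kl}$, for $1\leq k\leq a$ and $1\leq l\leq3$. Let $V$ be the space of complex quadrics in $(w,z)$ that vanish on $W\subseteq\{z=0\}$. For $g_j,h_k\in V$, define $Y\subseteq\bbP_K^{N+3a-1}$ by
\begin{align}
f_j(w)+x_1^3\,g_j(w,z)&=0&&(1\leq j\leq c),\label{eqn:first}\\
t_1z_{k1}^2+t_2z_{k2}^2+t_3z_{k3}^2+x_1^3\,h_k(w,z)&=0&&(1\leq k\leq a).\label{eqn:second}
\end{align}
Then $W_K\subseteq Y$, which gives a continuous map $W(\bbC)\to Y(K)$.

\begin{lem}
For general $g_j$ and $h_k$, the scheme $Y$ is a smooth Fano complete intersection.
\end{lem}

\begin{proof}
As $g_j$ and $h_k$ vary, our systems form a Zariski dense subset of $(V\otimes\overline K)^{c+a}$. The base locus of $V$ is $W$, so a general system is a smooth complete intersection away from $W$.

At each point of $W$, the differentials of $V$ span a space of dimension at least $3a$, because $V$ contains all the $w_iz_{kl}$. The systems whose differentials are dependent at that point thus have codimension at least $3a-(c+a)+1>\dim W$. So a general system is smooth along $W$ as well. Finally, $2(c+a)\leq N+3a-1$, so $Y$ is Fano.
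\end{proof}

\ssec{The retraction}

\sssec{}
Let $R=\bbC[[s,x_1,\dots,x_r]]$. Fix a real number $\theta>0$. Give $s$ weight $\theta$ and each $x_i$ weight $1$. For an element or a vector $u$ with entries in $R$, let $v(u)$ be the least weight of a monomial occurring in it, with $v(0)=\infty$. Let $\init(u)$ be the part of $u$ of weight $v(u)$. Its entries are polynomials.

\begin{lem}\label{lem:initial}
Let $(w,z)$ be a nonzero solution of \eqref{eqn:first} and \eqref{eqn:second} over $R$. Then $w\neq0$, and $\init(w)$ is a polynomial times a constant vector that represents a point of $W(\bbC)$.
\end{lem}

\begin{proof}
Set
$$
\alpha=2v(w),\qquad\beta=\min_{k,l}v(t_lz_{kl}^2),\qquad\gamma=\min(\alpha,\beta).
$$
Since $v(t_l)\leq2$, every coordinate has $v\geq\gamma/2-1$. So the terms $x_1^3g_j$ and $x_1^3h_k$ have $v\geq\gamma+1$.

Suppose $\beta\leq\alpha$, and take $k$ realizing the minimum $\beta$. The part of weight $\beta$ of \eqref{eqn:second} reads
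$$
x_1\zeta_1^2+x_2\zeta_2^2+x_1x_2\zeta_3^2=0,
$$
with polynomials $\zeta_l$ that are not all zero. This is impossible: the leading monomials of the nonzero summands differ in the parity of their exponents of $x_1$ and $x_2$.

Hence $\alpha<\beta$, and in particular $w\neq0$. The part of weight $\alpha$ of \eqref{eqn:first} gives $f_j(\init(w))=0$. Thus $\init(w)$ defines a rational map $\bbA^{r+1}\dto W$. It is constant, since $W$ contains no rational curve.
\end{proof}

\sssec{}
Represent a point $P\in Y(K)$ by a vector $(w,z)$ with entries in $A$. Let $\rho(P)\in W(\bbC)$ be the point given by the lemma. It is independent of the representative, because initial forms are multiplicative. Clearly $\rho$ is the identity on $W(\bbC)$. In view of Lemma \ref{lem:W}, the next statement completes the proof of Theorem \ref{thm:universal}.

\begin{prop}
The map $\rho:Y(K)\to W(\bbC)$ is continuous.
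\end{prop}

\begin{proof}
It suffices to show that, for each $e$, the graph of $\rho\circ q_e$ is closed in the compact space $Q_e(Y)\times W(\bbC)$.

\emph{Step 1.} The order of vanishing of $w$ takes finitely many values on $Q_e(Y)$. Its level sets are locally closed, and $\rho$ is algebraic on each of them. So the graph is constructible.

Let $(P,p)$ lie in its closure. There is then a holomorphic disc $s\mapsto P_s$ in $Q_e(Y)$ with $P_0=P$ and $\rho(P_s)\to p$ as $s\to0$ through nonzero values. Lift it to a vector $(w(s),z(s))$ that is nonzero at $s=0$. This is a solution over $R$. Write
$$
w(s)=\sum_{i,j}s^iw_{ij},
$$
where $w_{ij}$ is a vector of homogeneous polynomials of degree $j$ in $x_1,\dots,x_r$. Consider the Newton polygon, that is, the convex hull of the sets $(i,j)+\bbR_{\geq0}^2$ with $w_{ij}\neq0$.

\emph{Step 2.} By Lemma \ref{lem:initial}, $w(0)\neq0$. So the first vertex of the polygon has the form $(0,j_0)$, and $w_{0j_0}=\init(w(0))$ is a polynomial multiple of a vector representing $\rho(P)$.

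Let $(i_1,j_1)$ be the last vertex, so that $j_1$ is minimal. For small $s\neq0$, the initial form of $w(s)$ is $\sum_{i\geq i_1}s^iw_{ij_1}$, and it is a multiple of a vector representing $\rho(P_s)$. Divide by $s^{i_1}$ and let $s\to0$. We find that $w_{i_1j_1}$ is a multiple of a vector representing $p$.

\emph{Step 3.} Each compact edge of the polygon is the locus where $\theta i+j$ is minimal, for some $\theta>0$. By Lemma \ref{lem:initial} for this $\theta$, the coefficients at the two ends of the edge are multiples of the same constant vector. Going along the edges from the first vertex to the last gives $p=\rho(P)$.
\end{proof}

\end{document}
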